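# Equations over left-ordered groups and left-orderability of one-relator products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every equation over a left-ordered group, other than one conjugate to a constant, has a solution in a left-ordered overgroup whose order extends the given one. This solves a problem of Bludov and Glass. We deduce that a one-relator product of left-orderable groups is left-orderable whenever the relator is not a proper power. These groups were only recently shown to be torsion-free.

## 1. Introduction

Bludov and Glass asked the following question [4, Problem 2.33(i)].

> Given a right-ordered group $G$ and an equation $w(x_1,\dots,x_n,a_1,\dots,a_k)=1$ with $a_i\in G$, is there an order-embedding of $G$ into a right-ordered group containing a solution?

One must of course exclude words conjugate to a nontrivial constant. Left and right orders have the same positive cones, and we work with left orders.

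The question is closely tied to *one-relator products* $(A*B)/\langle\!\langle w\rangle\!\rangle$, where $w$ is not conjugate into $A$ or $B$.

### Previous results

- For locally indicable $A$ and $B$, Brodskiĭ [5], Howie [11] and Short [18] proved that the factors embed in the one-relator product. Howie [12] proved that the product is locally indicable if $w$ is not a proper power.
- Bludov and Glass [3] proved that amalgams of left-orderable groups over cyclic subgroups are left-orderable. This is the case $w=ab$. Adeleke and Holland [1] treated equations $u(x_1,\dots,x_n)=a$, with $u$ coefficient-free, in $\operatorname{Aut}(\mathbb R,<)$.
- Chen and Lodha [7], in their solution of the Wiegold problem, proved that left-orderable factors embed in the one-relator product. Thus equations over left-orderable groups are solvable in *some* overgroup.
- González, Mittal and Wood [10] proved that a one-relator product of left-orderable groups is relatively aspherical and torsion-free if $w$ is not a proper power.

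The recent solution of Howie's conjecture [16] treats nonsingular systems over arbitrary groups. Its conclusion does not include an order on the overgroup.

### New results

**Theorem A.** *Let $H$ be a left-ordered group and $F(X)$ a free group. If $w\in H*F(X)$ is not conjugate into $H$, then $H$ order-embeds in a left-ordered group in which $w=1$ has a solution.*

**Theorem B.** *Let $A$ and $B$ be left-orderable. Suppose that $w\in A*B$ is not conjugate into a factor and is not a proper power. Then $G=(A*B)/\langle\!\langle w\rangle\!\rangle$ is left-orderable. Moreover, every left order of $A$ extends to $G$.*

There is also a version with many relators. Let a group $\Lambda$ act on a tree without inversions and with trivial edge stabilizers. If $r\in\Lambda$ fixes no vertex, its *support* is the finite set of $\Lambda$-orbits of edges of its axis. A set $R$ of such elements is *staggerable* if the edge orbits can be totally ordered so that, for any two non-conjugate elements of $R$, one support has both a strictly smaller minimum and a strictly smaller maximum than the other.

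**Theorem C.** *Let $\Lambda$ be left-orderable and $R$ staggerable. Then the vertex stabilizers embed in $\Lambda/\langle\!\langle R\rangle\!\rangle$. If no element of $R$ is a proper power, then $\Lambda/\langle\!\langle R\rangle\!\rangle$ is left-orderable.*

Theorem C is the left-orderable analogue of the following form of Howie's theorem, which we use in Section 6.

**Theorem 1.1** (Antolín–Dicks–Linnell [2, Corollary A.2.4]). *If $\Lambda$ is locally indicable, $R$ is staggerable, and no element of $R$ is a proper power, then $\Lambda/\langle\!\langle R\rangle\!\rangle$ is locally indicable.*

### Method

The tower argument in [2] passes to the kernel of a map onto $\mathbb Z$, where the conjugates of a relator become a staggered family. Left-orderable groups can be finitely generated and perfect, so no such map need exist. Any left-orderable quotient can replace $\mathbb Z$, but the difficulty is to construct one.

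We therefore use staggering before a quotient is available. If a relator acts trivially on just an *interval* of an ordered set, its lifts at the points of that interval already form a staggered family. The extreme letters of these lifts give shorter equations. Induction on length then lets us enlarge the interval, after inserting new points into the ordered set.

A closed trajectory of the relator is a weak form of the stackings of [14, 7]. Our starting step, Lemma 4.3, follows Chen and Lodha in using the intermediate value theorem to produce one. The proofs do not rely on the results of [7], [10] or [16].

## 2. Staggered systems

We use the following standard facts; see [8].

- Left-orderability passes to subgroups, extensions, free products and ultraproducts.
- If $f\colon G\to L$ is a homomorphism, $L$ is left-ordered and $\ker f$ is left-orderable, then $G$ has a left order in which $f(g)>1$ implies $g>1$.
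- The group $\operatorname{Aut}(\Omega)$ of order automorphisms of a totally ordered set is left-orderable: well-order $\Omega$, and compare two automorphisms at the first point where they differ.
- Locally indicable groups are left-orderable [6].

Let $K$ be a group and $E$ a set of *letters*. A finite or left-infinite word
$$\cdots g_2e_2^{\varepsilon_2}g_1e_1^{\varepsilon_1}\qquad(g_i\in K,\ e_i\in E,\ \varepsilon_i=\pm1)$$
is *reduced* if $g_i\ne1$ whenever $e_{i+1}^{\varepsilon_{i+1}}=e_i^{-\varepsilon_i}$. The normal form theorem for $K*F(E)$ gives:

**(NF)** In a reduced word, the subword strictly between an occurrence of $e^{\varepsilon}$ and an occurrence of $e^{-\varepsilon}$ is nontrivial.

The *length* of a word is its number of occurrences of letters. A finite word of positive length is *cyclically reduced* if its periodic repetition is reduced. Every element not conjugate into $K$ is conjugate to such a word.

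We shall prove the following for every $n\ge1$.

**Alg$(n)$.** *If $H$ is left-ordered and $w\in H*\langle t\rangle$ is cyclically reduced of length $n$, then $H$ order-embeds in a left-ordered group containing a solution of $w=1$.*

Suppose $E$ is totally ordered. Write $\operatorname{lo}(r)$ and $\operatorname{hi}(r)$ for the least and greatest letters of a cyclically reduced word $r$. A family $(r_j)_{j\in J}$ of such words, indexed by a totally ordered set, is *staggered* if $\operatorname{lo}(r_j)$ and $\operatorname{hi}(r_j)$ are strictly increasing in $j$. Write $\operatorname{lo}J$ and $\operatorname{hi}J$ for the sets of these letters.

**Lemma 2.1.** *Let $n\le\infty$ and assume* Alg$(k)$ *for all $k<n$. Let $K$ be left-orderable and $(r_j)_{j\in J}$ staggered. Suppose that each of $\operatorname{lo}(r_j)$ and $\operatorname{hi}(r_j)$ occurs fewer than $n$ times in $r_j$. Then some homomorphism from $K*F(E)$ to a left-orderable group kills every $r_j$ and is injective on $K*F(E\setminus\operatorname{lo}J)$.*

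*Proof.* First let $J$ be finite. We prove by induction on $|J|$ that the homomorphism can be chosen injective on both $K*F(E\setminus\operatorname{lo}J)$ and $K*F(E\setminus\operatorname{hi}J)$. For $J=\varnothing$, take the identity. Otherwise it suffices to find one homomorphism for each subgroup and take their product. By symmetry, we treat the first subgroup.

Put $j=\min J$, $e=\operatorname{lo}(r_j)$, $J'=J\setminus\{j\}$ and $E'=E\setminus\{e\}$. The words indexed by $J'$ do not involve $e$. Induction gives $\theta\colon K*F(E')\to L'$ for these words.

Write a cyclic conjugate of $r_j$ as $f_ke^{\delta_k}\cdots f_1e^{\delta_1}$, where $1\le k<n$ and the $f_i$ do not involve $e$. All letters of $r_j$ are at most $\operatorname{hi}(r_j)$, so
$$f_i\in K*F(E'\setminus\operatorname{hi}J').$$
Since $\theta$ is injective on this subgroup, (NF) shows that $\theta(f_k)t^{\delta_k}\cdots\theta(f_1)t^{\delta_1}$ is cyclically reduced. By Alg$(k)$, it has a solution in a left-orderable overgroup of $L'$. Extend $\theta$ by sending $e$ to this solution. The extension kills $r_j$ and is injective on
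$$K*F(E'\setminus\operatorname{lo}J')=K*F(E\setminus\operatorname{lo}J).$$

For infinite $J$, take the ultraproduct of the homomorphisms obtained for finite subsets $J_0\subset J$, using an ultrafilter containing every set $\{J_0:j\in J_0\}$. ∎

## 3. Segments and tame extensions

A *segment* is a countable dense totally ordered set with distinct least and greatest elements. Every segment is isomorphic to $\mathbb Q\cap[0,1]$. For a countable group $H$, an *$H$-segment* is a segment with a left action of $H$ by order automorphisms. The action need not be faithful.

An automorphism is *trivial on* $[x,y]$ if it fixes this interval pointwise. It is *nowhere trivial on* $[x,y]$ if it is not trivial on any $[x',y']$ with $x\le x'<y'\le y$.

An *extension* $\Omega\subset\Omega'$ of $H$-segments is an inclusion preserving the order, the endpoints and the action. It is *tame*, or *$H$-tame*, if for all $h\in H$ and $x<y$ in $\Omega$:

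- if $h$ is trivial on $[x,y]$ in $\Omega$, then it is trivial on $[x,y]$ in $\Omega'$;
- if $h$ is nowhere trivial on $[x,y]$ in $\Omega$, then it is nowhere trivial on $[x,y]$ in $\Omega'$.

Tameness is transitive. We name intervals by their endpoints and read them in whichever extension is under discussion.

**Lemma 3.1.**

1. *Adjoining to $\Omega$ countably many $H$-orbits of points of its Dedekind completion gives a tame extension.*
2. *The union of a sequence $\Omega_0\subset\Omega_1\subset\cdots$ of tame extensions is tame over each term.*
3. *Given such a sequence and $\tau_m\in\operatorname{Aut}(\Omega_m)$, there are a common tame extension $\Omega^*$ and $\tau^*\in\operatorname{Aut}(\Omega^*)$ with the following property. Every first-order statement with parameters in $\bigcup\Omega_m$ that holds in $(\Omega_m,\tau_m)$ for all large $m$ holds in $(\Omega^*,\tau^*)$.*

In (3), the language has the order and function symbols for the elements of $H$ and for $\tau^{\pm1}$.

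*Proof.* Part (1) follows from continuity and the density of $\Omega$ in its completion. Part (2) holds because any two points of the union lie in some $\Omega_m$.

For (3), embed $\bigcup\Omega_m$ diagonally in a nonprincipal ultraproduct of the structures $(\Omega_m,\tau_m)$. Take a countable elementary substructure containing it. Łoś's theorem gives the stated property. The axioms for an $H$-segment, and the two conditions in the definition of tameness, are first-order. ∎

### Blowing up

Let $\Omega$ be a $\Gamma$-segment and put $\Omega^\circ=\Omega\setminus\{\max\Omega\}$. Let $L$ be a countable left-ordered group. Let $c\colon\Gamma\times\Omega^\circ\to L$ be a *cocycle*, meaning that
$$c(gh,x)=c(g,hx)\,c(h,x).$$

Order $I=\mathbb Z\times L\times\mathbb Q$ lexicographically, reversing the order of $L$ when the first coordinate is odd. Then $I$ is dense without endpoints. The group $L$ acts freely on $I$, preserving the order, by left multiplication in the middle coordinate. Each nontrivial element moves a coinitial and cofinal set of points upward, and another such set downward.

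Insert a copy $\{x\}\times I$ immediately after every $x\in\Omega^\circ$, and define
$$g(x,z)=(gx,\ c(g,x)z).$$
This gives an extension $\Omega_c$ of $\Gamma$-segments. For $x<y$ in $\Omega$, it has two properties.

**(B1)** If $g$ is trivial on $[x,y]$ in $\Omega$, and $c(g,z)=1$ for all $z\in[x,y)$, then $g$ is trivial on $[x,y]$ in $\Omega_c$.

**(B2)** If $c(g,z)\ne1$ for every fixed point $z\in[x,y)$ of $g$ in $\Omega$, then $g$ is nowhere trivial on $[x,y]$ in $\Omega_c$.

The first is immediate. For the second, $g$ fixes no new point of $[x,y]$, and every nondegenerate interval contains a new point.

Identify $\Omega$ with $\mathbb Q\cap[0,1]$. The *germ cocycle* $\kappa$ assigns to $(g,x)$ the right germ at $0$ of
$$q\longmapsto g(x+q)-g(x).$$
Its values generate a countable group $K$. This group is left-orderable, since it acts faithfully on the positive infinitesimals of a nonprincipal ultrapower $\mathbb Q^{\mathbb N}/\mathcal U$.

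If $gx=x$, then $\kappa(g,x)=1$ exactly when $g$ is trivial on $[x,y]$ for some $y>x$. Hence (B1) and (B2) imply:

**(B3)** Let $H\le\Gamma$. If $c=\theta\circ\kappa$ on $H\times\Omega^\circ$ for some injective homomorphism $\theta\colon K\to L$, then $\Omega_c$ is $H$-tame.

### The inductive statement

Consider a word
$$w=a_nt^{\varepsilon_n}\cdots a_1t^{\varepsilon_1}\qquad(a_i\in H,\ \varepsilon_i=\pm1),$$
with the $a_i$ and $\varepsilon_i$ extended periodically. Call $a_i$ a *pinch coefficient* if $\varepsilon_{i+1}=-\varepsilon_i$.

An interval $U=[u_0,u_1]$ in an $H$-segment, with $u_0<u_1$, is *admissible* for $w$ if every $a_i$ fixes $u_0$ and $u_1$, and every pinch coefficient is nowhere trivial on $U$. Admissibility persists in tame extensions.

For $g\in H*\langle t\rangle$ and $\tau\in\operatorname{Aut}(\Omega)$, let $g^\tau$ denote the automorphism obtained by substituting $\tau$ for $t$.

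**Dyn$(n)$.** *Let $H$ be any countable group, $\Omega$ an $H$-segment, $w$ a word of length $n$, and $U$ admissible for $w$. Then there are a tame extension $\Omega'$ and $\tau\in\operatorname{Aut}(\Omega')$, fixing the endpoints of $U$, such that $w^\tau$ is trivial on $U$.*

The behaviour of $w^\tau$ on $U$ depends only on $\tau|_U$. So we may always replace $\tau$ by the identity outside $U$.

**Lemma 3.2.** Dyn$(n)$ *implies* Alg$(n)$.

*Proof.* Let $H$ be countable and left-ordered. Let $\Omega$ be the lexicographic product $H\times\mathbb Q$ with two endpoints adjoined. Every nontrivial element of $H$ is nowhere trivial, so $\Omega$ is admissible for any cyclically reduced $w$. Dyn$(n)$ gives a solution in $\operatorname{Aut}(\Omega')$.

Order $\operatorname{Aut}(\Omega')$ using a well-ordering of $\Omega'$ that begins with $(1,0)$. Then $H\to\operatorname{Aut}(\Omega')$ is an order-embedding.

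For arbitrary $H$, apply this to each finitely generated subgroup $H_0$ containing the coefficients. Take an ultraproduct of the resulting ordered groups, using an ultrafilter containing every set $\{H_0:h\in H_0\}$. It contains an order-embedded copy of $H$ and a solution. ∎

## 4. Strands

Fix $w$ as above and put $\Gamma=H*\langle t\rangle$. For $i\ge1$, define elements of $\Gamma$ by
$$w_0=1,\qquad w_i=a_it^{\varepsilon_i}w_{i-1},\qquad
p_i=\begin{cases}w_{i-1}&\text{if }\varepsilon_i=1,\\ t^{-1}w_{i-1}&\text{if }\varepsilon_i=-1.\end{cases}$$
Thus $w_n=w$ and $p_{i+n}=p_iw$. We call the $p_i$ the *strands* of $w$. In computing $w^\tau x$, the $i$-th occurrence of $t$ uses exactly one value of $\tau$, namely its value at $p_i^\tau x$. We omit the superscript when $\tau$ is fixed.

More generally, given a tuple $\boldsymbol\tau=(\tau_1,\dots,\tau_n)$, define $w_i^{\boldsymbol\tau}$ and $p_i^{\boldsymbol\tau}$ for $i\le n$ by the same recursion, using $\tau_i$ at step $i$. Induction on $i$ gives the following.

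**Lemma 4.1 (locality).** *Let $\boldsymbol\tau$ be a tuple of automorphisms of $\Omega$, let $\boldsymbol\tau'$ be a tuple of automorphisms of an extension, and let $x\in\Omega$. If $\tau_i'$ agrees with $\tau_i$ at $p_i^{\boldsymbol\tau}x$ for every $i\le n$, then*
$$p_i^{\boldsymbol\tau'}x=p_i^{\boldsymbol\tau}x\quad(i\le n),\qquad w^{\boldsymbol\tau'}x=w^{\boldsymbol\tau}x.$$

For a nonempty set $T=\{i_1<\dots<i_k\}\subset\{1,\dots,n\}$, put $i_{k+1}=i_1+n$. Define a word of length $k$ in a new variable $s$, with coefficients in $\Gamma$:
$$v_T=b_ks^{\varepsilon_{i_k}}\cdots b_1s^{\varepsilon_{i_1}},\qquad b_j=p_{i_{j+1}}p_{i_j}^{-1}.$$
Suppose $b_j$ is a pinch coefficient, and write $i=i_j$ and $l=i_{j+1}$. The definition of the strands gives
$$b_j=\begin{cases}\gamma&\text{if }\varepsilon_i=-1,\\ t^{-1}\gamma t&\text{if }\varepsilon_i=1,\end{cases}
\qquad\text{where }\gamma=a_{l-1}t^{\varepsilon_{l-1}}\cdots t^{\varepsilon_{i+1}}a_i. \tag{4.1}$$
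When $l=i+1$, this means $\gamma=a_i$.

**Lemma 4.2 (substitution).** *Let $t$ act as $\tau$, and let $\sigma$ be another automorphism. Put $\tau_i=\tau\sigma$ for $i\in T$, and $\tau_i=\tau$ otherwise. If $q_1,\dots,q_k$ are the strands of $v_T$, then*
$$w^{\boldsymbol\tau}=p_{i_1}^{-1}\,v_T^\sigma\,p_{i_1},\qquad p_{i_j}^{\boldsymbol\tau}=q_j^\sigma\,p_{i_1}.$$

*Proof.* Let $\pi_i$ be the product of the automorphisms $p_m^{-1}\sigma^{\varepsilon_m}p_m$ over $m\in T$ with $m\le i$, with larger indices on the left. Induction on $i$ gives $w_i^{\boldsymbol\tau}=w_i\pi_i$. Telescoping gives
$$b_j\sigma^{\varepsilon_{i_j}}\cdots b_1\sigma^{\varepsilon_{i_1}}=p_{i_{j+1}}\pi_{i_j}p_{i_1}^{-1}.$$
The case $j=k$ is the first formula, since $p_{i_{k+1}}=p_{i_1}w$. For the second, note that for $i\in T$ the map $p_i^{\boldsymbol\tau}$ equals $p_i\pi_{i-1}$ if $\varepsilon_i=1$, and $\sigma^{-1}p_i\pi_{i-1}$ if $\varepsilon_i=-1$. ∎

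**Lemma 4.3 (a closed trajectory).** *Let $U=[u_0,u_1]$ be admissible for $w$, and let $u_0<x<u_1$. There are a tame extension, an automorphism $\tau$ fixing $u_0,u_1$, and a point $\varphi\in U$ such that*
$$w^\tau\varphi=\varphi\quad\text{and}\quad p_1^\tau\varphi=x.$$
*The same holds with the last condition replaced by $\tau p_1^\tau\varphi=x$.*

*Proof.* The points $p_1\varphi$ and $\tau p_1\varphi$ are $\varphi$ and $\tau^{\varepsilon_1}\varphi$, in an order determined by $\varepsilon_1$. It therefore suffices to arrange $w^\tau x=x$. This gives one assertion, and applying it to the word
$$t^{\varepsilon_1}w^{-1}t^{-\varepsilon_1}=a_1^{-1}t^{-\varepsilon_2}\cdots t^{-\varepsilon_n}a_n^{-1}t^{-\varepsilon_1},$$
for which $U$ is also admissible, gives the other.

Blow up using the germ cocycle of $H$, and then do the same with the order reversed. Both extensions are tame. Each pinch coefficient has nontrivial right germ at $u_0$ and nontrivial left germ at $u_1$. So it now moves downward some points of $U$ arbitrarily close to $u_0$, and moves upward some points arbitrarily close to $u_1$.

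Put $x_0=x$. For $i=1,\dots,n$, choose $z_i\in(u_0,u_1)$ and put $x_i=a_iz_i$, subject to two conditions:

- both $z_i$ and $x_i$ exceed all points chosen at earlier steps, including $x_0$;
- if $a_i$ is a pinch coefficient, then $x_i>z_i$.

Consider the pair $(x_{i-1},z_i)$ if $\varepsilon_i=1$, and the pair $(z_i,x_{i-1})$ if $\varepsilon_i=-1$. Both coordinates of these pairs increase strictly with $i$.

Identify the completion of $U$ with $[0,1]$. Some increasing homeomorphism $f_1$ has all these pairs on its graph, and then $w^{f_1}x=x_n>x$. Symmetrically, there is $f_0$ with $w^{f_0}x<x$.

The maps $f_\lambda=(1-\lambda)f_0+\lambda f_1$ are increasing homeomorphisms, and $w^{f_\lambda}x$ is continuous in $\lambda$. Hence $w^\tau x=x$ for some $\tau=f_\lambda$. Extend $\tau$ by the identity outside $U$. Enlarge the segment to its orbit under $\langle H,\tau\rangle$ in the completion. This extension is tame by Lemma 3.1(1). ∎

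## 5. The induction

**Theorem 5.1.** Dyn$(n)$ *holds for every $n\ge1$.*

For $n=1$, take $\tau=a_1^{-\varepsilon_1}$. For the rest of this section let $n\ge2$, and assume Dyn$(k)$ for all $k<n$. By Lemma 3.2, Alg$(k)$ also holds for $k<n$.

Fix $H$, a word $w$ of length $n$, and an admissible interval $U=[u_0,u_1]$. A *partial solution* is a triple $(\Omega,\tau,[\alpha,\beta])$ in which:

- $\Omega$ is a tame extension of the given $H$-segment;
- $\tau\in\operatorname{Aut}(\Omega)$ fixes $u_0$ and $u_1$;
- $\alpha\le\beta$ are points of $U$, and $w^\tau$ is trivial on $[\alpha,\beta]$.

A partial solution $(\Omega',\tau',[\alpha',\beta'])$ is a *continuation* of this one if $\Omega'$ is $H$-tame over $\Omega$, if $\alpha'\le\alpha$ and $\beta\le\beta'$, and if $\tau'$ agrees with $\tau$ at every point
$$p_i^\tau\varphi\qquad(1\le i\le n,\ \varphi\in[\alpha,\beta]\cap\Omega).$$
By locality, $p_i^{\tau'}\varphi=p_i^\tau\varphi$ for these $\varphi$, so continuation is transitive. A continuation is *upward* if $\alpha'=\alpha$.

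A point $\varphi$ is a *node* if $p_1\varphi=\dots=p_n\varphi$. The points $u_0$ and $u_1$ are nodes. The *top* and the *top set* of a partial solution are
$$y=\max_{1\le i\le n}p_i\beta,\qquad T=\{i\le n:p_i\beta=y\}.$$
Thus $\beta$ is a node exactly when $|T|=n$. Otherwise $\beta<u_1$, and so $y<u_1$.

### 5.1. The shorter equation is admissible

**Lemma 5.2.** *Suppose $|T|<n$. There is a continuation $(\Omega_1,\tau_1,[\alpha,\beta])$, with $\tau_1$ extending $\tau$, such that $[y,u_1]$ is admissible for $v_T$ in the $\Gamma$-segment $\Omega_1$.*

*Proof.* Let $\kappa\colon\Gamma\times\Omega^\circ\to K$ be the germ cocycle. Let $Z$ be the set of nodes in $[\alpha,\beta)$, and put
$$J=[\alpha,\beta)\setminus Z,\qquad Y=p_1Z.$$
Since $w$ fixes $Z$ pointwise, $p_iZ=Y$ for every $i\ge1$.

Take letters $E=\{e_x:x\in\Omega^\circ\setminus Y\}$, ordered by their subscripts. Because $\Gamma=H*\langle t\rangle$, there is a unique cocycle $c_0\colon\Gamma\times\Omega^\circ\to K*F(E)$ with
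$$c_0(h,x)=\kappa(h,x)\quad(h\in H),\qquad
c_0(t,x)=\begin{cases}\kappa(t,x)&\text{if }x\in Y,\\ e_x&\text{if }x\notin Y.\end{cases}$$
For $\varphi\in Z$, we have $c_0(w,\varphi)=\kappa(w,\varphi)=1$.

Now let $\varphi\in[u_0,u_1)\setminus Z$. No point $p_i\varphi$ lies in $Y$. Following the trajectory of $\varphi$ therefore gives a left-infinite word
$$W_\varphi=\cdots g_2\,e_{p_2\varphi}^{\varepsilon_2}\,g_1\,e_{p_1\varphi}^{\varepsilon_1},
\qquad g_i=\kappa(a_i,\ t^{\varepsilon_i}w_{i-1}\varphi).$$
This word is reduced. Indeed, suppose $\varepsilon_{i+1}=-\varepsilon_i$ and $p_{i+1}\varphi=p_i\varphi$. Then the pinch coefficient $a_i$ fixes the point $t^{\varepsilon_i}w_{i-1}\varphi\in[u_0,u_1)$. Admissibility of $U$ gives $g_i\ne1$.

For $\varphi\in J$, the word $W_\varphi$ is the periodic repetition of $r_\varphi=c_0(w,\varphi)$. Thus $r_\varphi$ is cyclically reduced of length $n$. Its extreme letters have subscripts $\min_ip_i\varphi$ and $\max_ip_i\varphi$. Both are strictly increasing in $\varphi$, so $(r_\varphi)_{\varphi\in J}$ is staggered. Since $\varphi$ is not a node, each extreme letter occurs fewer than $n$ times.

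Lemma 2.1 gives a homomorphism $\theta$ onto a countable left-orderable group, killing every $r_\varphi$ and injective on
$$M=K*F(E\setminus\operatorname{lo}J).$$
Put $c=\theta\circ c_0$ and $\Omega_1=\Omega_c$, and let $\tau_1$ be the action of $t$. By (B3), the extension is $H$-tame. By (B1), $w$ remains trivial on $[\alpha,\beta]$. So we have a continuation.

Every coefficient $b_j$ of $v_T$ fixes $u_1$. It also fixes $y$, since $p_{i_j}\beta=y$ for $1\le j\le k+1$.

Let $b_j$ be a pinch coefficient, and write $i=i_j$ and $l=i_{j+1}$. Suppose $b_j$ fixes $z\in[y,u_1)\cap\Omega$, and put $\varphi=p_i^{-1}z$. Then $\beta\le\varphi<u_1$ and $p_l\varphi=p_i\varphi=z$. So positions $i$ and $l$ of $W_\varphi$ carry the letter $e_z$ with opposite signs. Let $\widehat\gamma$ be the subword strictly between them. By (NF), $\widehat\gamma\ne1$. By (4.1),
$$c_0(b_j,z)\in\{\widehat\gamma,\ e_z^{-1}\widehat\gamma e_z\}.$$

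Since $l\le2n$, each letter of $\widehat\gamma$ has subscript $p_m\varphi'$, where $1\le m\le n$ and $\varphi'\in\{\varphi,w\varphi\}$. In both cases $\varphi'\ge\beta$. Hence, for every $\psi\in J$,
$$p_m\varphi'>p_m\psi\ge\min_{1\le\nu\le n}p_\nu\psi.$$
So no letter of $\widehat\gamma$ belongs to $\operatorname{lo}J$. Thus $\widehat\gamma\in M$, and $c(b_j,z)\ne1$. By (B2), $b_j$ is nowhere trivial on $[y,u_1]$ in $\Omega_1$. ∎

### 5.2. Continuing to a node

**Lemma 5.3.** *Suppose $|T|<n$. There are an upward continuation $(\Omega',\tau',[\alpha,\beta'])$ and an index $j\in\{1,\dots,n\}\setminus T$ such that $p_j^{\tau'}\beta'=y$.*

*Proof.* Apply Lemma 5.2. Then apply Dyn$(|T|)$ to the word $v_T$, the interval $[y,u_1]$, and the coefficient group $\Gamma$. We obtain a $\Gamma$-tame extension $\Omega'$ of $\Omega_1$ and an automorphism $\sigma$, equal to the identity outside $(y,u_1)$, such that $v_T^\sigma$ is trivial on $[y,u_1]$.

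Write $\tau$ for the action of $t\in\Gamma$ on $\Omega'$. By $\Gamma$-tameness, $w^\tau$ is still trivial on $[\alpha,\beta]$. Put $\tau'=\tau\sigma$, and let $\boldsymbol\tau$ be the tuple in Lemma 4.2.

The maps $\tau'$ and $\tau$ agree at all points $\le y$. For $\varphi\in[\alpha,\beta]$, every $p_i^\tau\varphi$ is at most $y$. Locality gives
$$w^{\tau'}\varphi=\varphi,\qquad p_i^{\tau'}\varphi=p_i^{\boldsymbol\tau}\varphi=p_i^\tau\varphi.$$

Define
$$\beta'=\min_{i\notin T}\,(p_i^{\boldsymbol\tau})^{-1}y,$$
and let $j$ attain the minimum. Then $\beta<\beta'<u_1$.

Let $\varphi\in[\beta,\beta']$. For $i\in T$, the $i$-th entry of $\boldsymbol\tau$ is $\tau'$. For $i\notin T$, it is $\tau$, which agrees with $\tau'$ at the point $p_i^{\boldsymbol\tau}\varphi\le y$. Locality and Lemma 4.2 give $p_i^{\tau'}\varphi=p_i^{\boldsymbol\tau}\varphi$ and
$$w^{\tau'}\varphi=w^{\boldsymbol\tau}\varphi=(p_{i_1}^\tau)^{-1}v_T^\sigma\,p_{i_1}^\tau\varphi=\varphi,$$
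since $p_{i_1}^\tau\varphi\in[y,u_1]$. Thus $w^{\tau'}$ is trivial on $[\alpha,\beta']$, and $p_j^{\tau'}\beta'=y$. ∎

Repeating this step need not reach a node in finitely many steps. However, a lower strand catches up with the previous top each time, and this forces the top set to grow in a limit.

**Lemma 5.4.** *Every partial solution has an upward continuation whose upper endpoint is a node.*

*Proof.* We show by induction on $k\le n$ that every partial solution has an upward continuation with top set of size at least $k$. The case $k=1$ is trivial.

Assume the assertion for some $k<n$. Suppose that a partial solution $S$ has no upward continuation with top set of size greater than $k$. Alternately applying the assertion for $k$ and Lemma 5.3, we obtain successive upward continuations
$$S_m=(\Omega_m,\tau_m,[\alpha,\beta_m])\qquad(m\ge0)$$
of $S$. Their top sets $T_m$ have size exactly $k$. If $y_m$ is the top of $S_m$, there is $j_m\notin T_m$ with
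$$p_{j_m}^{\tau_{m+1}}\beta_{m+1}\ge y_m. \tag{5.1}$$

Take $(\Omega^*,\tau^*)$ from Lemma 3.1(3). For each $m$, triviality of $w$ on $[\alpha,\beta_m]$ is a first-order statement true at all later stages. The same holds for each prescribed value of $\tau_m$ in the definition of continuation. So $(\Omega^*,\tau^*,[\alpha,\beta_m])$ continues $S_m$.

Let $\beta=\sup_m\beta_m$ in the completion of $\Omega^*$, and adjoin its orbit under $\langle H,\tau^*\rangle$. By Lemma 3.1(1) and continuity, we obtain an upward continuation of $S$ with interval $[\alpha,\beta]$.

The sequence $y_m$ is nondecreasing. Put $y_\infty=\sup_my_m$. For every $i\le n$,
$$p_i\beta=\sup_mp_i\beta_m\le y_\infty.$$
Some pair $(T,j)$ equals $(T_m,j_m)$ for infinitely many $m$. For $i\in T$, this gives $p_i\beta=y_\infty$. By (5.1), also $p_j\beta=y_\infty$. The new top set therefore has at least $k+1$ elements, a contradiction. ∎

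Call $[\alpha,\beta]\subset U$ a *patch* for $(w,\tau)$ if $w^\tau$ is trivial on it and both endpoints are nodes. The interval $p_i[\alpha,\beta]$ is then independent of $i$. Call it the *domain* of the patch, and call its image under $\tau$ the *range*.

**Corollary 5.5.** *For any countable coefficient group, any word of length $n$, any admissible interval $[u_0,u_1]$, and any $x\in(u_0,u_1)$, there are a tame extension, an automorphism fixing $u_0,u_1$, and a patch whose domain contains $x$. The same holds with "range" in place of "domain".*

*Proof.* Lemma 4.3 gives a partial solution with interval $[\varphi,\varphi]$. Apply Lemma 5.4, and then apply it with the order reversed. The second continuation keeps the upper endpoint and its strands, so that endpoint remains a node. Both continuations preserve $p_1\varphi$ and $\tau p_1\varphi$. ∎

### 5.3. Assembling the patches

*Proof of Theorem 5.1.* We use a back-and-forth construction. At stage $m$, we have a tame extension $\Omega_m$, an automorphism $\tau_m$ fixing $u_0,u_1$, and finitely many patches for $(w,\tau_m)$. Let $D_m\subset\Omega_m$ be the union of their domains. Each stage will be tame over the previous one and will retain all earlier patches, with
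$$D_m\subset D_{m+1},\qquad \tau_{m+1}|_{D_m}=\tau_m|_{D_m}.$$
Start with $\Omega_0=\Omega$, $\tau_0=\mathrm{id}$, and the patches $\{u_0\}$ and $\{u_1\}$.

Let $x\in U\cap\Omega_m$. We claim that we can arrange either of the following, as we choose:
$$x\in D_{m+1},\qquad\text{or}\qquad \tau_mx\in\tau_{m+1}D_{m+1}.$$
If $x\in D_m$, there is nothing to do. Otherwise, let $y_0<x<y_1$ be the nearest points of $D_m$ on either side. Each $y_\nu$ is the common image under all the strands of an endpoint of a patch.

Let $t$ act as $\tau_m$, and take $v=v_{\{1,\dots,n\}}$. Its coefficients $p_{i+1}p_i^{-1}$ fix $y_0$ and $y_1$. By (4.1), its pinch coefficients have the form $a_i$ or $t^{-1}a_it$, where $a_i$ is a pinch coefficient of $w$. They are therefore nowhere trivial on $U$. Hence $[y_0,y_1]$ is admissible for $v$.

Apply Corollary 5.5 with coefficient group $\Gamma$. We obtain a $\Gamma$-tame extension $\Omega_{m+1}$, an automorphism $\sigma$, and a patch $\Psi\subset[y_0,y_1]$ for $(v,\sigma)$ containing $x$ in its domain or range, as desired. We may take $\sigma$ to be the identity outside $(y_0,y_1)$.

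Let $\tau$ be the action of $t$ on $\Omega_{m+1}$, and put $\tau_{m+1}=\tau\sigma$. The old domains avoid $(y_0,y_1)$. By $\Gamma$-tameness and locality, the old patches remain patches, and their domains have the same endpoints. By Lemma 4.2, $(p_1^\tau)^{-1}\Psi$ is a patch for $(w,\tau_{m+1})$. Its domain is that of $\Psi$, and its range is the image under $\tau$ of the range of $\Psi$. This proves the claim.

Every $\Omega_m$ is countable. We can therefore schedule these steps so that, in $\Omega'=\bigcup\Omega_m$,
$$\bigcup_mD_m=U=\bigcup_m\tau_mD_m.$$
The extension $\Omega'$ is tame by Lemma 3.1(2). The maps $\tau_m|_{D_m}$ combine to an order automorphism $\tau_\infty$ of $U$, which we extend by the identity.

Let $\Phi$ be the set of points that lie in a patch at some finite stage. By locality, $w^{\tau_\infty}$ fixes $\Phi$ pointwise, and
$$p_1^{\tau_\infty}\Phi=\bigcup_mD_m=U.$$
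Since $p_1^{\tau_\infty}$ permutes $U$, we have $\Phi=U$. This proves Dyn$(n)$. ∎

By Lemma 3.2, Alg$(n)$ holds for every $n$. In particular, Lemma 2.1 applies with $n=\infty$.

## 6. Proofs of the main theorems

*Proof of Theorem A.* Conjugate $w$ to a cyclically reduced word, and choose a letter $t\in X$ occurring in it. Put $H'=H*F(X\setminus\{t\})$. The retraction $H'\to H$ has left-orderable kernel, so the given order extends to $H'$. By (NF), a cyclic conjugate of $w$ is cyclically reduced as a word in $t$ over $H'$. Apply Alg$(n)$, where $n$ is its length. ∎

*Proof of Theorem C.* We may assume that distinct elements of $R$ are non-conjugate. Let $E$ be the set of edge orbits, with an order witnessing staggerability.

**Step 1: a left-orderable quotient.** Let $K$ be the free product of the vertex groups of the quotient graph of groups. It is left-orderable. Since the edge groups are trivial, Bass–Serre theory [17, §I.5] identifies $\Lambda$ with a subgroup of the path group $K*F(E)$. Each vertex stabilizer is conjugate into $K$.

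Each $r\in R$ is conjugate in the path group to the word read along one period of its axis. This word is cyclically reduced, and its set of letters is the support of $r$. These words form a staggered family.

Lemma 2.1 therefore gives an epimorphism $\Lambda\to Q$, written $f\mapsto\bar f$, such that $Q$ is left-orderable, $R$ is killed, and every vertex stabilizer embeds. This proves the first assertion.

**Step 2: one storey of the tower.** We follow the "Type 2 transformation" of [2, proof of Theorem A.2.3], with $Q$ in place of $\mathbb Z$. The kernel $N$ of $\Lambda\to Q$ acts freely on the tree. Hence it is free, and so locally indicable.

Choose a *right*-invariant order on $Q$, and a representative edge $\tilde e$ of each $e\in E$. Identify the $N$-orbits of edges with $E\times Q$ by
$$Nf\tilde e\longmapsto(e,\bar f),$$
and order this set lexicographically.

For $r\in R$, let $\Sigma_r\subset E\times Q$ be its support for the action of $N$. This finite set projects onto its support for $\Lambda$. The $N$-support of $frf^{-1}$ is
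$$\{(e,\bar fq):(e,q)\in\Sigma_r\}.$$
Compare two conjugates $frf^{-1}$ and $f'r'f'^{-1}$.

- If $r\ne r'$, the first coordinates show that their supports are staggered.
- If $r=r'$ and $\bar f=\bar f'$, they are conjugate in $N$.
- If $r=r'$ and $\bar f<\bar f'$, then $\bar fq<\bar f'q$ for every $q$. So both the minimum and the maximum of the support increase strictly.

Thus the set of all $\Lambda$-conjugates of elements of $R$ is staggerable for $N$. Its normal closure in $N$ is $\langle\!\langle R\rangle\!\rangle$.

If $R$ contains no proper powers, Theorem 1.1 shows that $N/\langle\!\langle R\rangle\!\rangle$ is locally indicable, hence left-orderable. The exact sequence
$$1\to N/\langle\!\langle R\rangle\!\rangle\to\Lambda/\langle\!\langle R\rangle\!\rangle\to Q\to1$$
completes the proof. ∎

*Proof of Theorem B.* Apply Theorem C to the Bass–Serre tree of $A*B$ and the set $\{w\}$. This shows that $G$ is left-orderable and that the factors embed.

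Given a left order on $A$, extend it to $A\times B$. Conjugate $w$ to $a_1b_1\cdots a_mb_m$ with all syllables nontrivial. By Theorem A, the equation
$$a_1tb_1t^{-1}\cdots a_mtb_mt^{-1}=1$$
has a solution $\tau$ in a left-ordered group $L$ whose order extends that of $A\times B$. The assignments $a\mapsto a$ and $b\mapsto\tau b\tau^{-1}$ define a homomorphism $G\to L$ that is an order-embedding on $A$. Its kernel is left-orderable, so $G$ has a left order extending that of $A$. ∎

## 7. Consequences

Because the conclusions of Theorems A and B have the same form as their hypotheses, the theorems can be iterated.

**Corollary 7.1.** *Every left-ordered group order-embeds in a left-ordered group $\widehat H$ such that every equation over $\widehat H$ not conjugate to a constant has a solution in $\widehat H$.*

*Proof.* Well-order these equations over the given group and solve them successively by Theorem A, taking unions at limit stages. A cyclically reduced word remains cyclically reduced over an overgroup, so the theorem applies at each stage. Repeat this process countably many times and take the union. ∎

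Chen and Lodha [7] ask whether a free product of $n$ nontrivial left-orderable groups needs at least $n$ normal generators. We do not settle that question, but Theorem B excludes triangular sets of $n-1$ normal generators.

**Corollary 7.2.** *Let $A_1,\dots,A_n$ be nontrivial left-orderable groups, and let $w_j\in A_1*\dots*A_{j+1}$ be arbitrary for $1\le j<n$. Then*
$$(A_1*\dots*A_n)/\langle\!\langle w_1,\dots,w_{n-1}\rangle\!\rangle$$
*has a nontrivial left-orderable quotient.*

*Proof.* By induction, let $Q$ be such a quotient for the first $n-1$ factors. If the image of $w_{n-1}$ in $Q*A_n$ is conjugate into one factor, project onto the other. Otherwise, write it as a power of an element that is not a proper power, and apply Theorem B to that element. ∎

Our last consequence extends the Dicks–Linnell computation [9] for torsion-free one-relator groups.

**Corollary 7.3.** *Let $G$ be as in Theorem B. Over every field, the group algebra of $G$ has no zero divisors and only trivial units. Moreover,*
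$$b_p^{(2)}(G)=b_p^{(2)}(A)+b_p^{(2)}(B)\qquad\text{for all }p\ge0.$$

*Proof.* The first assertion holds for all left-orderable groups.

The group $N=\langle\!\langle w\rangle\!\rangle$ acts freely on the Bass–Serre tree of $A*B$, so it is a nontrivial free group. The first homology of the quotient graph is $N^{\mathrm{ab}}\ne0$. As a $\mathbb ZG$-module, it is generated by the cycle of $w$. This cycle is therefore a nonzero element $\xi$ of the edge module $\mathbb ZG$. Since $\mathbb ZG$ is a domain, we obtain an exact sequence
$$0\to\mathbb ZG\xrightarrow{\ \cdot\xi\ }\mathbb ZG\to\mathbb Z[G/A]\oplus\mathbb Z[G/B]\to\mathbb Z\to0.$$

Linnell [13] proved that, for a left-orderable group, every nonzero element of $\mathbb CG$ acts injectively on $\ell^2(G)$. Hence $\xi$ is invertible in the algebra $\mathcal U(G)$ of affiliated operators [15, Chapter 8]. It follows that $\operatorname{Tor}^{\mathbb ZG}_*(\mathcal U(G),\mathbb ZG/\mathbb ZG\xi)=0$. The long exact sequence and Shapiro's lemma now give
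$$H_p(G;\mathcal U(G))\cong H_p(A;\mathcal U(G))\oplus H_p(B;\mathcal U(G)).$$
Taking von Neumann dimensions, which are preserved by induction from subgroups [15, Chapters 6 and 8], gives the formula. ∎
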